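\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\RC}{\mathsf{RC}}
\newcommand{\GR}{\mathsf{GR}}
\newcommand{\GU}{\mathsf{GU}}
\newcommand{\ADR}{\mathsf{AD}_{\mathbb R}}
\newcommand{\MAp}{\mathsf{MA}^{+\omega_1}(\sigma\text{-closed})}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\ran}{\operatorname{ran}}
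\newcommand{\cl}{\operatorname{cl}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\bA}{\mathbb A}
\newcommand{\bV}{\mathbb V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\rest}{{\upharpoonright}}

\begin{document}

\title[Rado's Conjecture over Nairian models]{Rado's Conjecture is weaker than a Woodin limit of Woodin cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We force Rado's Conjecture over a minimal Nairian model. The extension satisfies $\ZFC$, the Continuum Hypothesis, and a reflection principle for games of length $\omega$ played on arbitrary sets. It follows that
\begin{enumerate}
\item Rado's Conjecture, previously known to be consistent relative to a strongly compact cardinal, is strictly weaker than a Woodin limit of Woodin cardinals, and
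\item the same bound holds for its conjunction with $\CH$ and the forcing axiom $\MAp$.
\end{enumerate}
The main step is a transfer theorem for the direct limit of a hod pair: below a small strong cardinal, the range of one iteration map can be grafted onto the range of another.
\end{abstract}

\subjclass[2020]{03E35, 03E45, 03E55, 03E57, 03E60}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A tree is \emph{special} if it is the union of countably many antichains.

\begin{definition}
\emph{Rado's Conjecture} ($\RC$) is the statement that every nonspecial tree has a nonspecial subtree of cardinality $\aleph_1$.
\end{definition}

Rado stated the conjecture for families of intervals in a linear order. Todor\v cevi\'c \cite{To83} proved that the two forms are equivalent and showed that $\RC$ is consistent. His proof collapses a large cardinal to $\omega_2$, and a strongly compact cardinal suffices. Rado's Conjecture has many of the consequences of Martin's Maximum, although it contradicts Martin's Axiom for $\aleph_1$. It implies Chang's Conjecture, the Singular Cardinal Hypothesis and the failure of $\square_\kappa$ for every uncountable $\kappa$ \cite{To93}. It also implies that every stationary set preserving poset is semiproper \cite{Do13}.

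Since $\RC$ reflects structures of every size to $\aleph_1$, it is natural to expect that its consistency needs something close to strong compactness. We show that it does not.

\begin{theorem}\label{main}
Let $N$ be a minimal Nairian model as in \S\ref{nairian}. Then $N$ has a class forcing extension, with no new $\omega$-sequences of ordinals, which satisfies
\[\ZFC+\CH+\RC+\MAp.\]
\end{theorem}

The last axiom says the following. Given a $\sigma$-closed poset, $\aleph_1$ dense sets and $\aleph_1$ names for stationary subsets of $\omega_1$, some filter meets the dense sets and interprets each name as a stationary set. It implies that stationary subsets of $[\lambda]^\omega$ reflect, for every $\lambda\geq\omega_2$ \cite{FMS}.

\begin{corollary}\label{strength}
The theory $\ZFC+\CH+\RC+\MAp$ has strictly lower consistency strength than $\ZFC+{}$``there is a Woodin cardinal which is a limit of Woodin cardinals.''
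\end{corollary}

\subsection{Forcing over Nairian models}
Nairian models were introduced by Blue, Larson and Sargsyan \cite{BLS1}, who used them to force failures of square at the $\omega_n$'s from less than a Woodin limit of Woodin cardinals. In \cite{BLS2} they forced Choice over a whole minimal Nairian model and obtained the failure of square everywhere. That paper names $\RC$ as an apparently strong principle whose known lower bounds come only from failures of square, and asks which natural principles are really strong.

Mohammadpour and Sargsyan \cite{MS} have since forced dense ideals on all uncountable regular cardinals over the same models. They also report a theorem of Blue, Sargsyan and Trang that the Strong Reflection Principle for $\omega_3$ can be forced over a Nairian model. Goldberg and Sargsyan \cite{GS} obtained Gitik's choiceless theorem that all uncountable cardinals can be singular from a Woodin limit of Woodin cardinals. Theorem \ref{main} adds reflection to $\aleph_1$, for trees and for stationary sets, with no bound on their size.

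\subsection{Countable submodels of Nairian models}
The arguments for the failure of square find a thread in a larger model and bring it back by definability. Specializing functions and winning strategies are not definable, so another method is needed. The supercompactness of $\omega_1$ in $N$ gives information about almost all countable submodels of $N$. However, the nonspecialness of a tree is witnessed by a stationary set of submodels, and a priori this set could have measure zero. We therefore need information about \emph{every} countable elementary submodel containing a fixed parameter. This is provided by the generic uniformization principle $\GU$ of Definition \ref{gu}.

\begin{theorem}\label{gumain}
Every minimal Nairian model as in \S\ref{nairian} satisfies $\GU$.
\end{theorem}

The closest earlier results are the uniformization theorems of \cite{MS}, which hold on sets that are large in the sense of the supercompactness measures.

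Part 1 derives Theorem \ref{main} from $\GU$ and uses no inner model theory. The idea of organizing reflection to $\aleph_1$ around games is due to K\"onig \cite{Ko04}, and the master condition argument is modeled on the usual one for the Levy collapse of a supercompact cardinal. Part 2 proves Theorem \ref{gumain}. Its main result, Theorem \ref{transfer}, is similar in spirit to the theory of condensing sets in \cite{LSA}.

\subsection{Future research}
Our games have length $\omega$. K\"onig \cite{Ko04} showed that reflection for games of length $\omega_1$ is equivalent to the generic supercompactness of $\omega_2$ by $\sigma$-closed forcing. The proof given here does not reach that principle.

\begin{question}
Is it consistent relative to a Woodin limit of Woodin cardinals that $\omega_2$ is generically supercompact by $\sigma$-closed forcing?
\end{question}

\section{Preliminaries}

\subsection{Game reflection}
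In the game $G(K,W)$, players I and II alternately choose elements of $K$ for $\omega$ moves, and II wins if the resulting sequence belongs to $W$.

\begin{definition}[$\GR$]\label{gr}
Let $\bA$ be a $\sigma$-closed poset and $\mathcal D$ a family of at most $\aleph_1$ dense subsets of $\bA$. Let $\lambda\geq\omega_1$ and $F\colon\lambda^\omega\to\lambda$. Suppose that $\bA$ forces that $\dot W\subseteq\lambda^\omega$ and that II has no winning strategy in $G(\lambda,\dot W)$. Then there are $K\subseteq\lambda$ and a filter $k\subseteq\bA$ such that
\begin{enumerate}
\item $\omega_1\subseteq K$, $|K|=\aleph_1$ and $F[K^\omega]\subseteq K$,
\item $k$ meets every member of $\mathcal D$, and
\item II has no winning strategy in $G(K,W_k)$, where
\[W_k=\{x\in K^\omega:\text{no $r\in k$ forces }x\notin\dot W\}.\]
\end{enumerate}
\end{definition}

\subsection{Minimal Nairian models}\label{nairian}
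Our background theory is $\ZF+\ADR+{}$``$\Theta$ is regular''${}+V=L(\mathcal P(\bR))$, together with Hod Pair Capturing. We assume that $\delta$ is a successor member of the Solovay sequence and that $\xi<\delta$ has the following properties in $\HOD$:
\begin{itemize}
\item $\xi$ is the least inaccessible limit of ${<}\delta$-strong cardinals, and
\item $\xi$ is a limit of Woodin cardinals.
\end{itemize}
Let $I=\bigcup_{\gamma<\xi}\gamma^\omega$ and $N=V_\xi\cap\HOD_I$. Then $N$ is a \emph{minimal Nairian model} in the sense of \cite[Definition 1.1]{BLS2} and \cite{MS}. By a theorem of Sargsyan, these hypotheses are consistent relative to a Woodin limit of Woodin cardinals; see \cite[\S1.1 and Theorem 8.1]{BLS1} and \cite[\S1]{MS}.

Write $\cH|\xi$ for the hod premouse with universe $V_\xi^{\HOD}$. In $N$, let $\sH$ be the collection of sets whose transitive closure is a surjective image of $\bR$.

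\begin{theorem}[Blue--Larson--Sargsyan]\label{bls}\leavevmode
\begin{enumerate}
\item $N=L_\xi(\cH|\xi,I)$, and $N\models\ZF+\DC+{}$``$\Theta$ is regular.'' Every set in $N$ is definable over $(N,\in,\cH|\xi)$ from a member of $I$. In $N$, every nonempty set is a surjective image of some $\gamma^\omega$.
\item In $N$, $\sH$ is the union of a continuous increasing sequence $\langle M_\alpha:\alpha<\Theta\rangle$ of transitive members of $\sH$. If $\sH\in V_\beta$ and $V_\beta^{\bR}\subseteq V_\beta$, then each $a\in V_\beta$ belongs to an elementary submodel of $V_\beta$ which includes $\sH$, is closed under $\omega$-sequences, and is a surjective image of $\sH$.
\item Suppose that $L$ is $N$-generic for a poset contained in $\sH$, and that $|\sH|=\Theta^N=\omega_2=2^{\omega_1}$ in $N[L]$. Then some full support class iteration $\bQ^{\mathrm{ac}}$ of collapses $\Col(\eta,X)$, with each $\eta\geq\omega_3$ regular, forces $\ZFC$ over $N[L]$.
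\end{enumerate}
\end{theorem}

For (1), see \cite[Theorems 8.1 and 10.6 and Corollary 10.17]{BLS1}. Part (2) is the first level of the theory $\mathsf{NT_{base}}$ verified in \cite{BLS2}, and (3) is the case $\alpha=1$ of \cite[Theorem 8.7]{BLS2}. Both are restated in \cite[\S2.4]{MS}.

\subsection{Generic uniformization}
Let $\sigma\prec V_\beta$ be countable and $C\in\sigma$. A function $e\colon\omega\to\sigma\cap C$ is \emph{$\sigma$-generic} if every dense subset of $C^{<\omega}$ in $\sigma$ contains an initial segment of $e$. If $\dot z\in\sigma$ is a $\Col(\omega,C)$-name for an element of $\omega^\omega$, then $\dot z[e]$ is the real whose values are forced by the initial segments of $e$.

\begin{definition}[$\GU$]\label{gu}
For every nonempty set $B$ and every $A\subseteq B^\omega\times\omega^\omega$ there are a surjection $f\colon C\to B$, a set $E\subseteq C^{<\omega}$, a $\Col(\omega,C)$-name $\dot z$ for a real, and a set $a$ with the following property. If $\beta$ is sufficiently large, $\sigma\prec V_\beta$ is countable, $a\in\sigma$, and $e\colon\omega\to\sigma\cap C$ is $\sigma$-generic, then
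\begin{enumerate}
\item if $e$ has an initial segment in $E$, then $(f\circ e,\dot z[e])\in A$, and
\item otherwise there is no $z$ with $(f\circ e,z)\in A$.
\end{enumerate}
\end{definition}

We always take $a$ to be a tuple listing $B,A,C,f,E$ and $\dot z$ among its entries.

\part{Forcing Rado's Conjecture}

In this part we use only Theorem \ref{bls} and the assumption that $N\models\GU$. The symbols $\Theta$ and $V_\beta$ are interpreted in $N$. Since $\Theta$ is regular, every function from $\bR$ to $\Theta$ is bounded. We may assume that $\bR\subseteq M_0$.

\section{The forcing extension}

Let $\bL\in N$ be the poset of countable partial functions $l$ on $\Theta\times\omega_1$ with $l(\alpha,i)\in M_\alpha$. Write $l\rest\alpha$ for the restriction of $l$ to $\alpha\times\omega_1$, and $\bL\rest\alpha$ for the set of these restrictions. For $\alpha<\Theta$, $\bL\rest\alpha$ is a surjective image of $\bR$. Let $L\subseteq\bL$ be $N$-generic.

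\begin{lemma}\label{levy}
In $N[L]$, $\CH$ holds and $|\sH|=\Theta=\omega_2=2^{\omega_1}$.
\end{lemma}

\begin{proof}
By $\DC$ and $\sigma$-closure, $\bL$ adds no $\omega$-sequences of members of $N$. Column $\alpha$ of $L$ maps $\omega_1$ onto $M_\alpha$. So $\CH$ holds, $|\sH|=|\Theta|$ and $\Theta\leq\omega_2$.

Let $\dot h$ name a function from $\omega_1$ to $\Theta$. For $l\in\bL$ and $i<\omega_1$, consider the least $\alpha'$ such that an extension of $l$ in $\bL\rest\alpha'$ decides $\dot h(i)$. Closing off, we find $\alpha<\Theta$ of cofinality $\omega_1$ such that, for each $i$, the conditions deciding $\dot h(i)$ are dense in $\bL\rest\alpha$. Hence the function has bounded range and a name in $\sH$. The lemma follows.
\end{proof}

Let $J\subseteq\bQ^{\mathrm{ac}}$ be $N[L]$-generic, and set $N^*=N[L][J]$. By Theorem \ref{bls}, $N^*\models\ZFC$. Every set in $N^*$ is added by a set-length initial segment $\bQ$ of $\bQ^{\mathrm{ac}}$. In such a $\bQ$, descending sequences of length at most $\omega_1$ have lower bounds, given by coordinatewise unions. In particular, $N^*$ has no new $\omega$-sequences of members of $N$.

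\begin{lemma}\label{smallhull}
In $N$, for arbitrarily large $\beta$, every $a\in V_\beta$ belongs to some $\tau\prec V_\beta$ such that
\begin{enumerate}
\item $\bR\subseteq\tau$, $\tau^\omega\subseteq\tau$, and $\tau$ is a surjective image of $\bR$, and
\item $\alpha=\tau\cap\Theta$ is an ordinal below $\Theta$, and $\tau\cap\bL=\bL\rest\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\beta$ of cofinality $\Theta$, so that $V_\beta^{\bR}\subseteq V_\beta$. Let $h$ map $\sH$ onto a submodel as in Theorem \ref{bls}(2) containing $a$ and $\langle M_\alpha:\alpha<\Theta\rangle$. For $\gamma<\Theta$, the set $h[M_\gamma]^\omega$ is a surjective image of $\bR$. So there is a least $\gamma'\in(\gamma,\Theta)$ such that $h[M_{\gamma'}]$ includes $\bR\cup h[M_\gamma]^\omega$ and contains witnesses for all true existential statements with parameters in $h[M_\gamma]$. Let $\tau=h[M_\gamma]$, where $\gamma$ is a large closure point of this operation of cofinality $\omega_1$. This gives (1). Every surjective image of $\bR$ which belongs to $\tau$ is a subset of $\tau$, and this gives (2).
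\end{proof}

We next read a $\tau$-generic filter from column $\alpha$ of $L$. Let $\dot\bS$ be an $\bL$-name for a $\sigma$-closed poset, let $\bP=\bL*\dot\bS$, and let $p_*=(l_*,\dot s_*)\in\bP$. Take $\tau$ and $\alpha$ as in Lemma \ref{smallhull} with $\dot\bS,\bP,p_*\in\tau$. In $N$, fix a surjection $b$ from $M_\alpha$ onto the set of $\bL$-names in $\tau$.

Given a sequence $\langle\dot s_j:j<i\rangle$ of names and a generic filter, define by recursion that $j$ is \emph{accepted} if $s_j\in\bS$, $s_j\leq s_*$, and $s_j\leq s_{j'}$ for every accepted $j'<j$. Call $l\leq l_*$ \emph{tidy} if its column $\alpha$ has domain $i+1$ for some $i$, and $l\rest\alpha$ forces that $i$ is accepted in the sequence $\langle b(l(\alpha,j)):j\leq i\rangle$. For such $l$ put
\[\Pi(l)=\bigl(l\rest\alpha,\ b(l(\alpha,i))\bigr).\]
Then $\Pi$ is order preserving, and its values lie in $\bP\cap\tau$ below $p_*$.

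\begin{lemma}\label{tidy}\leavevmode
\begin{enumerate}
\item Suppose that $l_0\geq l_1\geq\cdots$ are tidy and that $p\in\bP\cap\tau$ is below every $\Pi(l_n)$. Then there is a tidy $l$ below every $l_n$ with $\Pi(l)=p$.
\item If $D\in\tau$ is dense open in $\bP$, then the tidy $l$ with $\Pi(l)\in D$ are dense below $l_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $p=(l',\dot s)$. Then $l'\in\bL\rest\alpha$ extends every $l_n\rest\alpha$, and forces that $\dot s$ is below all conditions accepted so far. Obtain $l$ from $l'\cup\bigcup_nl_n$ by adding a $b$-preimage of $\dot s$ at the top of column $\alpha$.

For (2), take $l\leq l_*$, and extend it so that the domain of its column $\alpha$ is an ordinal. The corresponding sequence of names belongs to $\tau$, and the accepted conditions are forced to form a countable descending sequence. By $\sigma$-closure and elementarity there is $(l',\dot s)\in D\cap\tau$ such that $l'\leq l\rest\alpha$ forces $\dot s$ to be below them and below $\dot s_*$. Continue as in (1).
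\end{proof}

\begin{corollary}\label{nonew}
$N^*$ and $N[L]$ have the same subsets of $\omega_1$.
\end{corollary}

\begin{proof}
Let $\bS$ be an initial segment of $\bQ^{\mathrm{ac}}$, let $l_*\in L$, and let $\tau$ contain a given $\bP$-name for a subset of $\omega_1$. The conditions accepted from column $\alpha$ of $L$ have a lower bound below $s_*$. Since $\omega_1\subseteq\tau$, this bound decides the whole subset by Lemma \ref{tidy}(2).
\end{proof}

\section{Reflecting games}

\begin{theorem}\label{grthm}
$N^*\models\GR$.
\end{theorem}

\begin{proof}
Fix $\bA,\mathcal D,\lambda,F,\dot W\in N^*$ as in Definition \ref{gr}. Choose an initial segment $\bQ$ of $\bQ^{\mathrm{ac}}$ such that these objects, and an enumeration of $\mathcal D$, belong to $N[G_0]$, where $G_0$ is the induced generic for $\bP_0=\bL*\dot\bQ$. Choose a name $\dot\bA$ which is forced to be $\sigma$-closed, and let
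\[\bP=\bL*\dot\bQ*\dot\bA.\]
We regard $\dot W$ as a $\bP$-name, and write $p^-$ for the $\bP_0$-part of $p\in\bP$.

Work in $N$, and let $B=\bP\times\lambda$. Suppose that $d$ is a finite or infinite sequence from $B$, with $d(n)=(r_n,\zeta_n)$. Define $p_\emptyset=1$, and let $p_{d\rest(n+1)}$ be $r_n$ if $r_n\leq p_{d\rest n}$, and $p_{d\rest n}$ otherwise. For $d\in B^\omega$, call $x\in\lambda^\omega$ \emph{$d$-safe} if no lower bound of $\langle p_{d\rest n}:n<\omega\rangle$ forces $x\notin\dot W$. Put $(d,z)\in A$ if
\begin{quote}
$z$ codes a strategy for II in games on $\omega$, and $\langle\zeta_{y(n)}:n<\omega\rangle$ is $d$-safe for every run $y$ which follows that strategy.
\end{quote}
Let $C,f,E,\dot z,a$ witness $\GU$ for $A$. For $v\in C^{<\omega}$ write $p_v$ for $p_{f\circ v}$. Note that
\begin{equation}\label{proj}
\text{if $D\subseteq C^{<\omega}$ is dense, then }\{p_{v'}:v\subseteq v'\in D\}\text{ is dense below }p_v.
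\end{equation}
Fix a large $\beta$ as in Lemma \ref{smallhull}.

\begin{claim}\label{noE}
If $v\in E$, then $p_v^-\notin G_0$.
\end{claim}

\begin{proof}
Otherwise there is an $N^*$-generic $k^*\subseteq\bA$ such that $p_v$ belongs to $G=G_0*k^*$. We describe a winning strategy for II in $G(\lambda,W)$ in $N^*[k^*]$, contrary to hypothesis.

On the side, II builds an increasing chain of countable elementary submodels of $V_\beta$ containing $a$, and an increasing chain of finite sequences $v'\supseteq v$ with $p_{v'}\in G$. By \eqref{proj}, she can extend such a sequence into any dense set in $N$. She also records a run on $\omega$. When I plays $\zeta$, she does the following.
\begin{enumerate}
\item She extends her sequence so that $\zeta=\zeta_m$ for some $m$, and records $m$ as the move of I.
\item She extends it to decide the reply $m'$ of $\dot z$ and to have length greater than $m'$. She records $m'$ and plays $\zeta_{m'}$.
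\item She meets the next dense set on a list that eventually includes all dense sets in her models, and puts the resulting sequence into her next model.
\end{enumerate}
In the end she has a countable $\sigma\prec V_\beta$ and a $\sigma$-generic $e\supseteq v$. These and the run $x$ belong to $N$, as no $\omega$-sequences have been added. By $\GU$, $x$ is $(f\circ e)$-safe. Since $\bP$ is $\sigma$-closed, $G$ contains a lower bound of $\langle p_{e\rest n}:n<\omega\rangle$. Hence $x\in W$.
\end{proof}

By Claim \ref{noE}, some $p^*\in G_0$ is incompatible with $p_v^-$ for all $v\in E$. We may assume that $p^*$ forces the stated properties of $F$ and $\mathcal D$.

\begin{claim}\label{defeat}
In $N$, let $\sigma\prec V_\beta$ be countable with $a,\bP\in\sigma$. Let $p_0\geq p_1\geq\cdots$ be conditions in $\sigma$, with $p_0^-\leq p^*$, which meet every dense open subset of $\bP$ in $\sigma$. Let $s$ be a strategy for II with moves in $\sigma\cap\lambda$. Then there are a run $x\in(\sigma\cap\lambda)^\omega$ following $s$ and a lower bound of the $p_n$ which forces $x\notin\dot W$.
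\end{claim}

\begin{proof}
Let $g$ be the filter generated by the $p_n$. Using \eqref{proj}, build a $\sigma$-generic $e$ with every $p_{e\rest n}$ in $g$. By genericity, the $p_{e\rest n}$ also generate $g$, and the $\zeta_n$ enumerate $\sigma\cap\lambda$. By the choice of $p^*$, no initial segment of $e$ is in $E$. So by $\GU$ the strategy on $\omega$ induced by $s$ allows a run whose image $x$ is not $(f\circ e)$-safe.
\end{proof}

Now fix any $(l_*,\dot q_*)\leq p^*$ with $l_*\in L$. Apply the construction before Lemma \ref{tidy} to $\dot\bS=\dot\bQ*\dot\bA$ and $p_*=(l_*,\dot q_*,1)$, with $\tau\prec V_\beta$ containing $a$ and all the names chosen above. Put $K=\tau\cap\lambda$.

\begin{claim}\label{defeatall}
For every strategy $s\in N[L]$ for II with moves in $K$, there are a run $x\in K^\omega$ following $s$ and a tidy $l\in L$ such that $\Pi(l)$ forces $x\notin\dot W$.
\end{claim}

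\begin{proof}
Work in $N$. Suppose that $l'\leq l_*$ forces $\dot s$ to be such a strategy. Let $\rho$ be a countable elementary submodel of a much larger rank, containing $V_\beta,\tau,b,\dot s,l'$ and the other objects above. Then $\sigma=\rho\cap\tau$ is elementary in $V_\beta$.

Choose tidy conditions $l'\geq l_0\geq l_1\geq\cdots$ in $\rho$ meeting every dense open subset of $\bL$ in $\rho$. They decide the restriction of $\dot s$ to positions from $\sigma\cap\lambda$, and this restriction is a strategy with moves in $\sigma\cap\lambda$. By Lemma \ref{tidy}(2), the conditions $p_n=\Pi(l_n)$ satisfy the hypotheses of Claim \ref{defeat}. So there are a run $x$ following the restriction and a lower bound $p$ of the $p_n$ which forces $x\notin\dot W$.

Since $\tau^\omega\subseteq\tau$, both $x$ and $\langle p_n:n<\omega\rangle$ are in $\tau$, and we may take $p\in\tau$. By Lemma \ref{tidy}(1), some tidy $l$ below all the $l_n$ has $\Pi(l)=p$. This $l$ forces that $x$ follows $\dot s$. The claim follows by density.
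\end{proof}

In $N[L]$, let $q$ be a lower bound of the $\bQ$-parts of the accepted conditions. As $(l_*,\dot q_*)$ varies, the conditions $q$ obtained in this way are dense below the $\bQ$-part of $p^*$. So we may assume that $q$ is in the generic filter. Then $\Pi(l)^-\in G_0$ for every tidy $l\in L$, and the $\bA$-parts of these $\Pi(l)$ generate a filter $k$.

By Lemma \ref{tidy}(2), $k$ meets every member of $\mathcal D$. Each $x\in K^\omega$ is in $\tau$, so $F(x)$ is decided by a member of $G_0\cap\tau$ and belongs to $K$. Also $\omega_1\subseteq K$, and $|K|=\aleph_1$ in $N[L]$. By Corollary \ref{nonew}, every strategy on $K$ in $N^*$ belongs to $N[L]$. By Claim \ref{defeatall}, none of them wins $G(K,W_k)$ for II.
\end{proof}

\section{Consequences of game reflection}

In this section we work in $\ZFC$. Let $T$ be a tree of height at most $\omega_1$. In round $j$ of the game $G_T$, I plays a set $S_j\subseteq T$, and II plays a countable partial function $c_j\colon T\to\omega$ extending her previous moves. The first player to break these rules loses. If neither does, let $c=\bigcup_jc_j$. Then II wins if for every $t\in T$ there is an $n$ such that
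\begin{enumerate}
\item[(a)] no $u<_Tt$ has $c(u)=n$, and
\item[(b)] whenever $t\in S_j$, some $u\in S_j$ has $c(u)=n$.
\end{enumerate}

\begin{lemma}\label{nonspecial}
If $T$ is nonspecial, then II has no winning strategy in $G_T$.
\end{lemma}

\begin{proof}
Let $s$ be a strategy. For $t\in T$, let $X_t$ be the Skolem hull of $\{T,s\}\cup\{u:u<_Tt\}$ in a large $H_\chi$. Say that $t$ \emph{reflects} if every $S\in X_t$ with $t\in S\subseteq T$ contains a predecessor of $t$.

Some node reflects. Otherwise, for each $t$ of limit height there is $r(t)<_Tt$ such that $t$ is a minimal element of some set in $X_{r(t)}$. For $t$ of successor height, let $r(t)$ be its immediate predecessor. Then $r$ is regressive, and each fiber of $r$ is a countable union of antichains. By the pressing down lemma for trees \cite{To81}, $T$ is special, a contradiction.

Fix a reflecting $t$. We build a run following $s$ whose positions lie in $X_t$. At step $n$ we have a position $p$. Let $S\in X_t$ be the set of nodes which receive the value $n$ in some position extending $p$ and following $s$. If $t\in S$, then some $u<_Tt$ is in $S$. As $u\in X_t$, we can pass to a longer position in $X_t$ in which $u$ receives $n$, and then (a) fails for $n$. If $t\notin S$, let I play $T\setminus S$, and then (b) fails for $n$. So $t$ shows that II loses the run.
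\end{proof}

\begin{theorem}\label{conseq}
$\GR$ implies $\RC$ and $\MAp$.
\end{theorem}

\begin{proof}
Let $T$ be nonspecial. We may assume that its height is at most $\omega_1$, since a chain of type $\omega_1$ is nonspecial. Identify a large $H_\chi$ with a cardinal $\lambda$, and let $F$ code the Skolem functions of $(H_\chi,\in,T)$ and the formation of $\omega$-sequences. Apply $\GR$ with $\bA$ trivial, using Lemma \ref{nonspecial}. We get $M\prec H_\chi$ of size $\aleph_1$, with $T\in M$ and $M^\omega\subseteq M$, such that II has no winning strategy in $G_T$ with moves restricted to $M$.

Suppose that $c^*\colon T\cap M\to\omega$ is injective on chains. Let II answer $S_j$ by adding to her function, for each $n\in c^*[S_j\cap M]$, a pair $(u,n)\in c^*$ with $u\in S_j$. Her moves, and the whole run, belong to $M$. If she loses, then by elementarity some $t\in T\cap M$ witnesses this. But $n=c^*(t)$ satisfies (a) and (b). This contradiction shows that $T\cap M$ is nonspecial.

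For $\MAp$, let $\dot S_i$ ($i<\omega_1$) be $\bA$-names for stationary subsets of $\omega_1$. Take $\lambda=\omega_1$, and put $x\in\dot W$ if $\sup_{n\geq2}x(n)\notin\dot S_{x(1)}$. In the extension II has no winning strategy: after she names $i$, I plays cofinally in a limit ordinal in $S_i$ which is closed under her strategy. Let $k$ be given by $\GR$. If $\{\zeta:\exists r\in k\ r\Vdash\zeta\in\dot S_i\}$ were disjoint from a club, then II would win $G(\omega_1,W_k)$ by naming $i$ and then playing members of the club above all earlier moves.
\end{proof}

\part{Generic uniformization in Nairian models}

\section{Notation, conventions and preliminary results}

We return to the background universe of \S\ref{nairian}. A \emph{pair} is a countable lbr hod pair in the sense of \cite{St}. We denote a pair and its premouse by the same letter. Strategies act on countable stacks, and an \emph{iterate} is a countable iterate with no drop on the main branch, carrying the tail strategy. By full normalization, an iterate $R$ of $Q$ is reached by a single normal tree $\cT_{Q,R}$ \cite{SS,Sch}. A \emph{morphism} $t\colon Q\to R$ is an elementary embedding such that the strategy of $Q$ is the $t$-pullback of the strategy of $R$.

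By the $\HOD$ analysis \cite[Chapter 11]{St}, there is a pair $P$ whose direct limit $\cH$ is an initial segment of $\HOD$ with the following properties: $\cH\models\ZFC$, $\delta$ is a cutpoint Woodin cardinal of $\cH$, and $\cH$ has a limit of Woodin cardinals above $\delta$. If $Q$ is mouse equivalent to $P$, let $\pi_Q\colon Q\to\cH$ be the direct limit map. Let $\cP$ be the set of such $Q$ with $\delta\in\ran\pi_Q$. Then $\cP$ is ordinal definable. Write $x_Q$ for $\pi_Q^{-1}(x)$. Successor cardinals are computed in $\cH$.

\begin{fact}[Comparison, copying and Dodd--Jensen, \cite{St,Sch}]\label{basic}\leavevmode
\begin{enumerate}
\item Countably many members of $\cP$ have a common iterate $R$, and $\ran\pi_R$ can be made to include any given countable subset of $\cH$. Iteration maps are morphisms and commute with the maps $\pi_Q$.
\item The pullback of a pair along an elementary embedding is a pair. A stack on $Q$ can be copied along a morphism $Q\to R$. The copy maps are morphisms and commute with the iteration maps.
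\item If $t\colon Q\to R$ is a morphism between pairs equivalent to $P$, then $\pi_Q\leq\pi_R\circ t$ on ordinals. No iterate of a pair is a proper initial segment of another, and the iteration map to a given iterate is unique.
\end{enumerate}
\end{fact}

A \emph{level} is an ordinal below $\xi$ which is $0$, a ${<}\delta$-strong cardinal of $\cH$, or a limit of such cardinals. The least level above a level $\nu$ is denoted $\nu'$. Both $\nu'$ and the largest level below or equal to a given ordinal are definable in $\cH$ using the parameter $\delta$. A tree on $Q$ is \emph{above $\nu$} if its critical points exceed $\nu_Q$. An iterate $R$ of $Q$ is \emph{$\nu$-bounded} if the generators of $\cT_{Q,R}$ are below $\nu_R$.

There is no measurable limit of levels, so the following instance of \cite[Lemma 9.9]{BLS1} applies. For $\nu=0$ it is trivial.

\begin{fact}[Splitting]\label{split}
Let $R$ be an iterate of $Q\in\cP$, and let $\nu\in\ran\pi_R$ be a level. Then $\cT_{Q,R}=\cT_{Q,S}{}^\frown\cT_{S,R}$, where $S$ is a $\nu$-bounded iterate of $Q$ and $\cT_{S,R}$ is above $\nu$. Thus $\ran\pi_S$ is the Skolem hull of $\ran\pi_Q\cup(\nu\cap\ran\pi_R)$, and it includes $\ran\pi_R\cap\cH|\nu^+$.
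\end{fact}

Suppose that $\cT$ is a normal tree on $R$ above $\nu$, leading to an iterate $R_1$. Suppose also that $u\colon R\to S=\Ult(R,F)$ is the ultrapower by an extender $F$ whose measures concentrate on finite subsets of $\nu_R$. Let $c\colon R_1\to S_1^*$ be the copy map into the last model of $u\cT$. The \emph{factor map} from $\Ult(R_1,F)$ to $S_1^*$ sends $[b,h]_F$ to $c(h)(b)$.

\begin{fact}[Normalization]\label{normal}
Let $R_1$ be an iterate of $R\in\cP$ by a normal tree $\cT$ above the level $\nu>0$. Let $S_1$ be a $\nu$-bounded iterate of $R_1$, so that $S_1=\Ult(R_1,F)$ for the derived extender $F$ of length $\nu_{S_1}$. Then $S=\Ult(R,F)$ is an iterate of $R$ with iteration map the ultrapower map, $S_1$ is an iterate of $S$ above $\nu$, and the factor map $S_1\to S_1^*$ is a morphism.
\end{fact}

The first two assertions are \cite[Theorem 8.8]{BLS1}, which identifies $\cT_{S,S_1}$ as the minimal $F$-copy of $\cT$. The factor maps form a weak tree embedding of the minimal copy into the ordinary copy. So the last assertion is an instance of very strong hull condensation \cite{SS}.

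The next lemma is a standard use of generic interpretability, as in \cite[\S10]{BLS1}.

\begin{lemma}\label{interp}
For every formula $\varphi$ there is a formula $\varphi^*$ with the following property. Let $Q\in\cP$, and let $g$ be $Q$-generic for a poset in $Q|\delta_Q$. Let $x\in Q[g]$ be a countable sequence bounded in $\xi_Q$, and let $z\in Q[g]$ be a real. Then
\[(N,\in,\cH|\xi)\models\varphi(\pi_Q\circ x,z)\iff(Q[g],Q)\models\varphi^*(x,z,\delta_Q).\]
\end{lemma}

\begin{proof}
After collapsing $\bR$, iterate $Q$ above $\delta_Q$, using its next $\omega$ Woodin cardinals, to a model $Q_\omega$ such that $\bR^V$ is the set of reals of a symmetric collapse of $Q_\omega[g]$. By \cite[\S11.1]{St}, the strategy of $Q|\delta_Q$ is uniformly definable in this symmetric extension. From it one defines $\cH|\delta$ and $\pi_Q\rest\delta_Q$, since $\delta$ is a cutpoint. One also defines $I$, since each member of $I$ is coded by an iterate and a real. Hence one defines $N$. Let $\varphi^*$ say that the homogeneous collapse forces $\varphi$ to hold of the objects so defined. The iteration map lifts to an elementary map $Q[g]\to Q_\omega[g]$ fixing $x$, $z$ and $\delta_Q$, and the equivalence follows.
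\end{proof}

\section{Bases and hulls}

\begin{definition}
A \emph{base} is a set of the form $\ran\pi_Q$ with $Q\in\cP$. A \emph{hull} is a countable $Y\prec\cH$ which includes a base. We write $Y[w]$ for the Skolem hull of $Y\cup w$ in $\cH$.
\end{definition}

If $Y$ is a hull, let $\bar Y$ be its transitive collapse, with the strategy pulled back from any $R\in\cP$ such that $Y\subseteq\ran\pi_R$. By Fact \ref{basic}, the strategy does not depend on $R$, we have $\bar Y\in\cP$, and inclusions of hulls induce morphisms.

A \emph{congruence} is an isomorphism between hulls whose collapses are equal as pairs. Congruences restrict to congruences of subhulls. We use the same word for isomorphisms between sets of the form $Y\cap\cH|\nu'$ when the corresponding initial segments of the collapses are equal as pairs. The strategy of such an initial segment depends only on the set $Y\cap\cH|\nu'$.

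Every hull $Y$ has a unique congruence onto a base, namely the collapse followed by $\pi_{\bar Y}$. We denote it by $m_Y$. So $Y$ is a base if and only if $m_Y$ is the identity. By Fact \ref{basic}(3),
\begin{equation}\label{mono}
Y\subseteq Y'\ \Longrightarrow\ m_Y(\zeta)\leq m_{Y'}(\zeta)\leq\zeta\quad\text{for all ordinals }\zeta\in Y.
\end{equation}
It follows that $m_Y$ is the identity on every base included in $Y$, and that an increasing countable union of bases is a base. By Fact \ref{split} and elementarity, if $X\subseteq Y$ is a base and $\nu\in Y$ is a level, then
\begin{equation}\label{gen}
Y\cap\cH|\nu^+\subseteq X[Y\cap\nu].
\end{equation}

Suppose that $Y\subseteq\ran\pi_R$ and that $\cT$ leads from $\bar Y$ to an iterate $Q_1$. Copy $\cT$ to $R$, with final copy map $t_1\colon Q_1\to R_1$. We call $Y'=\ran(\pi_{R_1}\circ t_1)$ a \emph{copy extension} of $Y$ by $\cT$. It satisfies $Y\subseteq Y'$, $\bar Y'=Q_1$ and $m_Y\subseteq m_{Y'}$.

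The first lemma says that a base is determined below $\nu'$ by the strategies of its extensions below $\nu$.

\begin{lemma}\label{tails}
Let $Z^0,Z^1$ be bases containing the level $\nu$, and let $h\colon Z^0\cap\cH|\nu'\to Z^1\cap\cH|\nu'$ be an isomorphism. Suppose that, for cofinally many countable $w\subseteq\nu$, $h$ extends to a congruence
\[Z^0[w]\cap\cH|\nu'\longrightarrow Z^1[w]\cap\cH|\nu'\]
which fixes $w$ pointwise. Then $h$ is the identity.
\end{lemma}

\begin{proof}
By restriction, the hypothesis holds for all countable $w\subseteq\nu$. Let $R$ be a common iterate of $\bar Z^0$ and $\bar Z^1$, and let $w=\nu\cap\ran\pi_R$. By Fact \ref{split}, $Z^i[w]=\ran\pi_{S^i}$, where $R$ is an iterate of $S^i$ above $\nu$. By hypothesis, $S^0$ and $S^1$ agree as pairs up to their common version of $\nu'$.

No cardinal in $(\nu,\nu')$ is ${<}\nu'$-strong in $\cH$, since it would be ${<}\delta$-strong. So the extenders with a given critical point in this interval have indices bounded below $\nu'$. Hence there are cofinally many successor cardinals $\gamma<\nu'_{S^0}$ of $S^0$ such that no extender of $S^0$ or $S^1$ with critical point in $(\nu_{S^0},\gamma]$ has index at least $\gamma$.

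Fix such a $\gamma$, and let $K=S^0|\gamma=S^1|\gamma$. The tree $\cT_{S^i,R}$ consists of a tree based on $K$ followed by a tree above the image of $\gamma$. The two first parts iterate the pair $K$ to initial segments of the pair $R$. By Fact \ref{basic}(3), they reach the same segment by the same map. So $\pi_{S^0}$ and $\pi_{S^1}$ agree on $K$. As $\gamma$ was arbitrarily large, $h$ is the identity.
\end{proof}

The second lemma commutes an iteration above $\nu$ with an extension below $\nu$.

\begin{lemma}\label{commute}
Let $Y$ be a hull containing the level $\nu>0$. Let $Y'$ be a copy extension of $Y$ by a normal tree $\cT$ above the preimage of $\nu$, and let $w\subseteq\nu$ be countable. If $m_Y\subseteq m_{Y[w]}$, then $m_{Y'}\subseteq m_{Y'[w]}$.
\end{lemma}

\begin{proof}
Let $Q,Q_1,U,U_1$ be the collapses of $Y,Y',Y[w],Y'[w]$, and let $u\colon Q\to U$ be induced by inclusion. The hulls $Y$ and $Y'$ agree on $\cH|\nu^+$. So $U=\Ult(Q,F)$ and $U_1=\Ult(Q_1,F)$, where $F$ is the extender derived from $u$ below the preimage of $\nu$. Let $\psi\colon U_1\to U_1^*$ be the factor map into the last model of $u\cT$. As a map of premice, $\psi$ depends only on $u$ and $\cT$.

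We claim that $\psi$ is a morphism. Let $R$ and $R_1$ be as in the definition of $Y'$. Choose a $\nu$-bounded iterate $S_1$ of $R_1$ with $w\subseteq\ran\pi_{S_1}$. Let $S$ and $S_1^*$ be given by Fact \ref{normal} for the copy of $\cT$ on $R$. Then $Y[w]\subseteq\ran\pi_S$, which gives a morphism $U\to S$. Copying $u\cT$ along it gives a morphism $U_1^*\to S_1^*$. The two composites
\[U_1\to S_1\to S_1^*\qquad\text{and}\qquad U_1\xrightarrow{\ \psi\ }U_1^*\to S_1^*\]
agree on the image of $Q_1$ and on the generators of $F$, so they are equal. The three maps other than $\psi$ are morphisms. The claim follows, and so the strategy of $U_1$ is determined by the morphism $u$ and the tree $\cT$.

Now let $Y^\circ$ and $w^\circ$ be the images of $Y$ and $w$ under $m_{Y[w]}$. By hypothesis $Y^\circ=\ran\pi_Q$, and the inclusion $Y^\circ\subseteq Y^\circ[w^\circ]$ induces the same morphism $u$. The base $Z=\ran\pi_{Q_1}$ is a copy extension of $Y^\circ$ by $\cT$, with $R=Q$. By the claim, $Z[w^\circ]$ collapses to the same pair $U_1$. Since $m_{Z[w^\circ]}$ is the identity on $Z$, the map $Q_1\to U_1$ commutes with the direct limit maps. That is, $m_{Y'}\subseteq m_{Y'[w]}$.
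\end{proof}

\section{The transfer theorem}

\begin{theorem}\label{transfer}
Let $X$ and $Z$ be bases, and let $\theta_0\in X$ be a level such that $X\cap\cH|\theta_0^+\subseteq Z$. Then $X[Z\cap\nu]$ is a base for every level $\nu\in Z$ with $\nu\leq\theta_0$.
\end{theorem}

The difficulty is that $Z\cap\nu$ is produced using extenders from high up in $Z$, which are unrelated to those of $X$. We will iterate with the extenders of two bases alternately, and show that the two sides never disagree about where the new points belong. The proof is by induction on $\nu$, for all $X$, $Z$ and $\theta_0$ at once.

\subsection{Sweeps}\label{sweeps}
In this subsection and the next, $\theta>0$ is a level such that Theorem \ref{transfer} holds for all $\nu\leq\theta$. We fix bases $X^0,X^1$ containing $\theta$ such that $X^0\cap\cH|\theta^+=X^1\cap\cH|\theta^+$.

For $y\subseteq\theta+1$, the set $X^i[y]\cap\cH|\theta^+$ does not depend on $i$. Put $\cl(y)=X^i[y]\cap(\theta+1)$, and call a countable $y$ \emph{closed} if $y=\cl(y)$. If $y$ is closed, $\eta\leq\theta$ is a level and $w\subseteq\eta$, then
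\begin{equation}\label{closure}
\cl(y\cup w)\cap\eta=\cl((y\cap\eta)\cup w)\cap\eta.
\end{equation}
Indeed, the least element $\eta^*$ of $y\setminus\eta$ is a level. By \eqref{gen}, every function on finite subsets of $\eta^*$ with values in $\eta^*$ which belongs to $X^i[y]$ belongs to $X^i[y\cap\eta]$.

For closed $y$, write $m^i_y$ for $m_{X^i[y]}$. If $\eta\in y$ is a level, then
\begin{equation}\label{local}
m_{X^i[y\cap\eta]}\subseteq m^i_y.
\end{equation}
To see this, let $Z=\ran m^i_y$. Then $m^i_y$ restricts to a congruence from $X^i[y\cap\eta]$ onto $X^i[Z\cap m^i_y(\eta)]$, which is a base by the induction hypothesis.

\begin{definition}
Let $y$ be closed and $i\in\{0,1\}$. An \emph{$i$-sweep} from $y$ is a countable sequence $\langle y_\alpha,R_\alpha:\alpha\leq\alpha^*\rangle$ constructed as follows.
\begin{enumerate}
\item $y_0=y$, $R_0\in\cP$ and $X^0\cup X^1\cup y\subseteq\ran\pi_{R_0}$.
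\item At step $\alpha$ we choose a level $\nu\in y_\alpha\cap\theta$, larger than the levels chosen earlier. We choose a normal tree on the collapse of $Y=X^i[y_\alpha\cap\nu']$ which is above the preimage of $\nu$ and leads to an iterate, with generators below that iterate's version of $\nu'$. Then $R_{\alpha+1}$ is the last model of its copy on $R_\alpha$, and
\[y_{\alpha+1}=\cl(y_\alpha\cup(Y'\cap\nu')),\]
where $Y'$ is the resulting copy extension. This is a \emph{move at $\nu$}.
\item At limits we take the union of the $y_\alpha$ and the direct limit of the $R_\alpha$.
\end{enumerate}
The sweep is \emph{below $\eta$} if all its moves are at levels less than $\eta$.
\end{definition}

Initial segments of sweeps are sweeps. For a move at $\nu$, \eqref{closure} gives
\[Y'=X^i[y_{\alpha+1}\cap\nu']\quad\text{and}\quad y_{\alpha+1}\cap\nu=y_\alpha\cap\nu.\]

\begin{lemma}\label{sweeplemma}\leavevmode
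\begin{enumerate}
\item If an $i$-sweep leads from $y$ to $y^+$, then $m^i_y\subseteq m^i_{y^+}$.
\item Let $y$ be closed, let $\eta\in y$ be a level, and let $c\subseteq m^i_y(\eta)$ be countable. For any permitted $R_0$ there is an $i$-sweep below $\eta$ from $y$ to some $y^+$ with $c\subseteq m^i_{y^+}[y^+\cap\eta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define hulls $Y_\alpha\supseteq X^i[y_\alpha]$, starting with $Y_0=X^i[y]$. At each move, copy the chosen tree first to $\bar Y_\alpha$ and from there to $R_\alpha$, and let $Y_{\alpha+1}$ be the copy extension. Take unions at limits. The last hull is a copy extension of $Y_0$ by a countable stack, so its $m$-map extends $m^i_y$. Now apply \eqref{mono} to $Y_0\subseteq X^i[y^+]\subseteq Y_{\alpha^*}$.

(2) Let $y^\circ=m^i_y[y]$. As $\mu$ ranges over the levels up to $\theta$, there are countably many sets $B_\mu=X^i[y^\circ\cap\mu]$, and each is a base by \eqref{local}. Let $W\supseteq c$ be the range of $\pi_R$ for a common iterate $R$ of their collapses.

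We go through the levels $\mu\in W\cap m^i_y(\eta)$ in increasing order. On reaching $\mu$ we will have
\[m^i_{y_\alpha}[y_\alpha]=\cl(y^\circ\cup(W\cap\mu)).\]
This set contains $\mu$ by \eqref{gen}; let $\nu$ be its preimage. By \eqref{closure}, $X^i[y_\alpha\cap\nu']$ is congruent to $B_{\mu'}[W\cap\mu]$. By two applications of Fact \ref{split}, the latter is a base, and its collapse iterates above $\mu$ to a $\mu'$-bounded iterate whose base is $X^i[W\cap\mu']$. Use this tree for a move at $\nu$. By (1) and \eqref{local}, the displayed equation then holds for $\mu'$. By (1) it persists at limits. At the end, $m^i_{y^+}[y^+]$ includes $W\cap m^i_y(\eta)$.
\end{proof}

\subsection{Agreement of the two sides}

\begin{proposition}\label{balance}
Suppose that $y$ is obtained from $\cl(\emptyset)$ by finitely many sweeps, each on either side. Then $m^0_y$ and $m^1_y$ agree on $y$.
\end{proposition}

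\begin{proof}
Both maps fix $X^i\cap\cH|\theta^+$ pointwise, so agreement on a subset of $y$ implies agreement on its closure. Suppose that the proposition fails. Choose a sequence of sweeps ending in $y$, and a level $\nu$, such that the maps disagree on $y\cap[\nu,\nu')$. Take $\nu$ as small as possible, and subject to this, take the number $n$ of moves at $\nu$ as small as possible. Then $\nu\in y$, and the two maps agree below $\nu$ after every finite sequence of sweeps.

By \eqref{closure}, deleting all moves at levels above $\nu$ leaves the other moves valid and does not change anything below $\nu'$. So we may assume that there are no such moves. If $n=0$, then $y=\cl(y\cap\nu)$ and there is no disagreement. Hence $n>0$.

Say that the last move at $\nu$ is made on side $i$ and leads from $y_1$ to $y_2$. It replaces $Y=X^i[y_1\cap\nu']$ by a copy extension $Y'$, and all later sweeps are below $\nu$. Let $y^+$ be obtained from $y$ by any $(1-i)$-sweep below $\nu$.

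\begin{claim}
For $l=0,1$, the map $m^l_{y^+}$ agrees with $m^l_y$ on $y\cap\nu'$.
\end{claim}

\begin{proof}
We may assume that $\nu>0$, since otherwise $y^+=y$. For $l=1-i$ the claim is Lemma \ref{sweeplemma}(1). For $l=i$, agreement on $y\cap\nu$ follows, because the two sides agree below $\nu$.

Let $z$ be either $y$ or $y^+$, and put $w=z\cap\nu$. Delete the move from $y_1$ to $y_2$ from the sequence leading to $z$. The later moves depend only on the part below $\nu$, so they remain valid, and the shortened sequence ends in $\cl(y_1\cup w)$. It has $n-1$ moves at $\nu$. So the two sides agree below $\nu'$ at each of its stages. Each sweep preserves the values of its own side, and therefore it preserves the values of both sides below $\nu'$. By \eqref{closure} and \eqref{local}, this gives $m_Y\subseteq m_{Y[w]}$.

Lemma \ref{commute} now gives $m_{Y'}\subseteq m_{Y'[w]}$. Since $Y'[w]=X^i[z\cap\nu']$, we get $m_{Y'}\subseteq m^i_z$ from \eqref{local}. So $m^i_y$ and $m^i_{y^+}$ agree on $Y'$. As $y\cap\nu'$ is generated by $Y'$ and $y\cap\nu$, the claim follows.
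\end{proof}

Let $\mu=m^0_y(\nu)=m^1_y(\nu)$; these are equal by \eqref{gen}. Let $Z^l$ be the image of $X^l[y\cap\nu']$ under $m^l_y$, which is a base by \eqref{local}. Let $h$ be the restriction of $m^1_y\circ(m^0_y)^{-1}$ to $Z^0\cap\cH|\mu'$. Finally, let $w^\circ$ be the common image of $y^+\cap\nu$ under $m^0_{y^+}$ and $m^1_{y^+}$.

By the claim, $m^l_{y^+}$ restricts to a congruence from $X^l[y^+\cap\nu']$ onto $Z^l[w^\circ]$. The two domains have the same intersection with $\cH|\nu'$. So $h$ extends to a congruence between the parts of $Z^0[w^\circ]$ and $Z^1[w^\circ]$ below $\mu'$, fixing $w^\circ$ pointwise. By Lemma \ref{sweeplemma}(2), the possible $w^\circ$ are cofinal among the countable subsets of $\mu$. By Lemma \ref{tails}, $h$ is the identity. This contradicts the choice of $y$.
\end{proof}

\subsection{The proof of Theorem \ref{transfer}}
Assume the theorem for all levels below $\nu$, and let $Y=X[Z\cap\nu]$. Since $X\cap\cH|\theta_0^+\subseteq Z$, we have $Y\cap\cH|\nu=Z\cap\cH|\nu$. The map $m_Y$ is the identity on $X$. So it suffices to show that it is the identity on $Z\cap\theta'$ for each level $\theta\in Z\cap\nu$.

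Fix such a $\theta$. Let $Y^\circ=\ran m_Y$ and $X^0=X[Z\cap\theta]$. By induction $X^0$ is a base, so $m_Y$ is the identity on it. By \eqref{gen}, the bases $X^0$, $Z$ and $Y^\circ$ all contain $\theta$ and have the same intersection with $\cH|\theta^+$. We verify the hypothesis of Lemma \ref{tails} for
\[h=m_Y\rest\cH|\theta'\colon Z\cap\cH|\theta'\longrightarrow Y^\circ\cap\cH|\theta'.\]
If $\theta=0$, it holds because $m_Y$ is a congruence. Assume that $\theta>0$, and let $c\subseteq\theta$ be countable.

Apply \S\ref{sweeps} with $X^1=Y^\circ$. By Lemma \ref{sweeplemma}(2), there is a $0$-sweep with $R_0=\bar Y$, leading from $\cl(\emptyset)$ to some $y^\circ$, such that $w=m^0_{y^\circ}[y^\circ\cap\theta]$ includes $c$.

Choose $R\in\cP$ with $Y\cup Z\subseteq\ran\pi_R$. The sweep produces a stack on $\bar Y$. Copy this stack to $R$ along the morphism induced by $Y\subseteq\ran\pi_R$. The final copy map induces a congruence $j$, defined on the last base of the sweep, which extends $m_Y^{-1}$. In particular $j$ fixes $X^0$ pointwise. It carries the given sweep to a $0$-sweep for the choice $X^1=Z$, starting with $R$ and ending in $y=j[y^\circ]$. Moreover $m^0_y\circ j=m^0_{y^\circ}$ on $y^\circ$.

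Proposition \ref{balance}, applied to both sweeps, shows that
\[m_{Z[y]}\colon Z[y]\to Z[w]\qquad\text{and}\qquad m_{Y^\circ[y^\circ]}\colon Y^\circ[y^\circ]\to Y^\circ[w]\]
act on $y$ and $y^\circ$ as $m^0_y$ and $m^0_{y^\circ}$ do. They fix $Z$ and $Y^\circ$ respectively. Also $j$ restricts to a congruence $Y^\circ[y^\circ]\to Y[y]$. Finally, $Y[y]$ and $Z[y]$ have the same intersection with $\cH|\theta'$, because $Y$ and $Z$ do and $\theta'$ is regular in $\cH$. Hence, below $\theta'$, the composite
\[m_{Y^\circ[y^\circ]}\circ j^{-1}\circ m_{Z[y]}^{-1}\]
is a congruence from $Z[w]$ to $Y^\circ[w]$ which extends $h$ and fixes $w$ pointwise. By Lemma \ref{tails}, $h$ is the identity. \qed

\begin{corollary}\label{allhulls}
Let $X$ be a base and $\theta\in X$ a nonzero level. There is $a\in N$ such that, for all sufficiently large $\beta<\xi$ and all countable $\sigma\prec V_\beta^N$ containing $a$, the set $Z=X[\sigma\cap\theta]$ is a base and $Z\cap\cH|\theta=\sigma\cap\cH|\theta$.
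\end{corollary}

\begin{proof}
The set $\mathcal B=\{Z\cap\cH|\theta^+:Z\text{ is a base}\}$ is ordinal definable, so it belongs to $N$. It is cofinal among the countable subsets of $\cH|\theta^+$. Let $a=(\mathcal B,\cH|\theta^+,X\cap\cH|\theta^+)$.

Given $\sigma$, elementarity provides bases $Z_n$ whose intersections with $\cH|\theta^+$ belong to $\sigma$, increase with $n$, include $X\cap\cH|\theta^+$, and have union $\sigma\cap\cH|\theta^+$. By Theorem \ref{transfer}, each $X[Z_n\cap\theta]$ is a base. So their union $Z$ is a base. The last assertion holds because $X\cap\cH|\theta^+\subseteq\sigma$.
\end{proof}

\section{The proof of Theorem \ref{gumain}}

Fix $B,A\in N$ as in Definition \ref{gu}. Take a surjection onto $B$ from some $\gamma_0^\omega$, and extend it by a constant value to $f_0\colon I\to B$. Choose $\gamma\in[\gamma_0,\xi)$ and $s\in\gamma^\omega$ such that $A$ and $f_0$ are definable from $s$ over $(N,\in,\cH|\xi)$. We identify $(\gamma^\omega)^\omega$ with $\gamma^{\omega\times\omega}$. There is then a formula $\varphi$ such that, for $e_0\in(\gamma^\omega)^\omega$,
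\[(N,\in,\cH|\xi)\models\varphi(\langle s\rangle^\frown e_0,z)\iff(f_0\circ e_0,z)\in A.\]
Let $\varphi^*$ be given by Lemma \ref{interp}.

\subsection{The witnesses}
Consider the Vop\v enka poset of nonempty ordinal definable subsets of the spaces $(\gamma^\omega)^n$, where one set extends another if its projection is contained in the other. Since $N\models\ZF$, this poset has an ordinal definable copy $\bV\in\cH|\xi$. Write $A_c$ for the set corresponding to $c\in\bV$. The map $c\mapsto A_c$ belongs to $N$. Let $\dot x\in\cH|\xi$ be the natural name for the generic element of $(\gamma^\omega)^\omega$.

Let $\delta_1<\xi$ be a Woodin cardinal of $\cH$ above $\gamma$ and the rank of $\bV$, and put $\bV^+=\bV\times\Col(\omega,\delta_1)$. Working in $\cH$, let $D$ be the set of $c\in\bV$ such that $(c,\emptyset)$ forces $\exists z\,\varphi^*(\dot x,z,\delta)$. By the homogeneity of the collapse, this statement is decided by the first coordinate of the generic. Let $\dot z_0\in\cH|\xi$ be a $\bV^+$-name for a real which is forced to be a witness whenever there is one.

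Let $C=\gamma^\omega\times\delta_1$, and let $f$ be $f_0$ applied to the first coordinate. Write the coordinates of a sequence $v$ from $C$ as $v_0$ and $v_1$. Say that $v$ \emph{meets} $(c,r)\in\bV^+$ if $r\subseteq v_1$ and some initial segment of $\langle s\rangle^\frown v_0$ lies in $A_c$.

\begin{claim}\label{vop}
If $O\in\cH$ is dense open in $\bV^+$, then the $v\in C^{<\omega}$ which meet a member of $O$ are dense.
\end{claim}

\begin{proof}
Fix $v$, of length $n$. The set $O'=\{c:\exists r\supseteq v_1\ (c,r)\in O\}$ is dense open and ordinal definable. The set of members of $(\gamma^\omega)^{n+1}$ with no extension in $\bigcup_{c\in O'}A_c$ is ordinal definable. If it were nonempty, it would be a condition with no extension in $O'$. So $\langle s\rangle^\frown v_0$ has such an extension, and we extend $v_1$ accordingly.
\end{proof}

Let $E$ be the set of $v$ which meet $(c,\emptyset)$ for some $c\in D$. Define a $\Col(\omega,C)$-name $\dot z$ by letting $v$ force $\dot z(n)=m$ when $v$ meets a condition forcing $\dot z_0(n)=m$. By Claim \ref{vop}, it names a real. All of these objects are in $N$.

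Choose a level $\theta>\delta_1$ with $\dot x,\dot z_0\in\cH|\theta$, and a base $X$ containing $\theta,\gamma,\delta_1,\bV,\dot x$ and $\dot z_0$. Let $a$ list the parameter of Corollary \ref{allhulls} and the members of $N$ defined above.

\subsection{The verification}
Let $\sigma\prec V_\beta^N$ be countable with $a\in\sigma$, and let $e$ be $\sigma$-generic. By Corollary \ref{allhulls}, there is $Q\in\cP$ with
\[X\subseteq\ran\pi_Q\quad\text{and}\quad\ran\pi_Q\cap\cH|\theta=\sigma\cap\cH|\theta.\]
The conditions in $\bV^+\cap\sigma$ met by $e$ form a filter. By Claim \ref{vop}, its preimage $g\times h$ under $\pi_Q$ is $Q$-generic. Let $x\in Q[g]$ be the interpretation of $\dot x_Q$. Then $\pi_Q\circ x=\langle s\rangle^\frown e_0$, and the interpretation of $(\dot z_0)_Q$ is $\dot z[e]$. By elementarity, $e$ has an initial segment in $E$ if and only if $g$ meets $D_Q$.

If $g$ meets $D_Q$, then $\varphi^*(x,\dot z[e],\delta_Q)$ holds in $Q[g\times h]$. By Lemma \ref{interp}, $(f\circ e,\dot z[e])\in A$. This is clause (1) of $\GU$.

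For clause (2), suppose that $(f\circ e,z)\in A$ for some $z$. Do a genericity iteration of $Q$ at $(\delta_1)_Q$, with critical points above $\gamma_Q$ and the rank of $\bV_Q$. This gives an iterate $R$ and an $R[g]$-generic $h'\subseteq\Col(\omega,(\delta_1)_R)$ with $z\in R[g\times h']$. We have $\pi_R\circ x=\pi_Q\circ x$. By Lemma \ref{interp}, $\varphi^*(x,z,\delta_R)$ holds in $R[g\times h']$. So $g$ meets $D_R=D_Q$, and $e$ has an initial segment in $E$. \qed

\section{The proof of Theorem \ref{main}}

By Theorem \ref{gumain}, $N\models\GU$, so Part 1 applies. The model $N^*$ satisfies $\ZFC+\CH$ and has no new $\omega$-sequences of ordinals. It satisfies $\GR$ by Theorem \ref{grthm}, and hence $\RC$ and $\MAp$ by Theorem \ref{conseq}. This proves Theorem \ref{main}.

Since $N$ is a set, the hypotheses of \S\ref{nairian} prove the consistency of $\ZFC+\CH+\RC+\MAp$. Those hypotheses are consistent relative to a Woodin limit of Woodin cardinals, and Corollary \ref{strength} follows. \qed

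\end{document}
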